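\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[a4paper,hmargin=28mm,vmargin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\db}{\bar\partial}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Id}{Id}

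\title[Ample normal bundles and analytic cohomology]{Ample normal bundles and the analytic cohomology of complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $Y$ be a submanifold of codimension $q$ with ample normal bundle in a
compact complex manifold $Z$. We prove that every coherent analytic sheaf
on $Z\setminus Y$ has finite-dimensional cohomology in degrees at least
$q$. Thus the cohomological form of the Hartshorne--Schneider conjecture is
true, although the conjecture itself is false. We also prove Hartshorne's
comparison conjecture: for projective $Z$, the algebraic and analytic
cohomology of $Z\setminus Y$ agree in these degrees. The first theorem gives
an analytic characterization of ample vector bundles that does not pass to
the dual bundle.
\end{abstract}
\maketitle

\section{Introduction}

Positivity of the normal bundle of a submanifold controls the cohomology of
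its complement. If a smooth divisor in a compact complex manifold has ample
normal bundle, then the complement is strongly pseudoconvex, and its higher
coherent cohomology is finite-dimensional. Hartshorne \cite{Hartshorne68}
found the algebraic counterpart in every codimension. If $Y$ is a smooth
subvariety of codimension $q$ with ample normal bundle in a smooth complex
projective variety $Z$, then coherent algebraic sheaves on $Z\setminus Y$
have finite-dimensional cohomology in degrees at least $q$.

The analytic problem has been approached through the theory of Andreotti and
Grauert. A complex manifold $U$ is \emph{$q$-convex} if it has a smooth
exhaustion whose Levi form has at most $q-1$ nonpositive eigenvalues off a
compact set. It is \emph{cohomologically $q$-convex} if
$\dim H^i(U,\cF)<\infty$ for all $i\ge q$ and all coherent analytic sheaves
$\cF$ on $U$. The first property implies the second \cite{AG}. The analytic
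version of Hartshorne's theorem would therefore follow from the next
statement; see \cite[Conjecture~4.1]{Demailly99}.

\begin{conjecture}[Hartshorne--Schneider]\label{conj:hs}
In a projective manifold, the complement of a submanifold of codimension $q$
with ample normal bundle is $q$-convex.
\end{conjecture}

This was proved by Barth \cite{Barth} in projective space, by Schneider
\cite{Schneider} for Griffiths-positive normal bundles, and by Sommese
\cite{Sommese} for globally generated ones. Ample bundles need not be
Griffiths positive, as Du--Xie \cite{DX} recently showed; see also
\cite{OpenAI}. Liu--Wan \cite{LW} then disproved
Conjecture~\ref{conj:hs}. They found surfaces with ample normal bundle in
rational fourfolds whose complements are not $2$-convex.

These examples leave open the finiteness theorem that convexity was meant to
provide. We prove that it holds in general.

\begin{theorem}\label{thm:finite}
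Let $Z$ be a compact complex manifold, and let $Y\subset Z$ be a closed
complex submanifold of codimension $q\ge1$ with ample normal bundle. Then
\[
 \dim H^i(Z\setminus Y,\cF)<\infty\qquad(i\ge q)
\]
for every coherent analytic sheaf $\cF$ on $Z\setminus Y$.
\end{theorem}

The sheaf $\cF$ need not extend across $Y$, and $Z$ need not be projective
or K\"ahler.

The second problem asks whether the algebraic and analytic groups are the
same. Since $Z\setminus Y$ is not compact, Serre's comparison theorem
\cite{Serre56} does not apply. Hartshorne raised the question in
\cite[Chapter~VI]{Hartshorne70}; see also \cite{KP}.

\begin{conjecture}[Hartshorne]\label{conj:comparison}
Let $Y$ be a submanifold of codimension $q$ with ample normal bundle in a
projective manifold $Z$, and put $U=Z\setminus Y$. For every coherent
algebraic sheaf $\cF$ on $U$, the natural map
$H^i(U,\cF)\to H^i(U^{\an},\cF^{\an})$ is bijective for $i\ge q$.
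\end{conjecture}

Hartshorne treated $Z=\PP^n$ by means of Barth's work. Kosarew--Peternell
\cite{KP} obtained comparison theorems under analytic convexity hypotheses
on the normal bundle, of the kind that the examples of \cite{LW} show to be
stronger than ampleness. We prove the conjecture, together with a local
statement that compares convergent and formal cohomology along $Y$.

\begin{theorem}\label{thm:comparison}
Let $Y$ be a compact submanifold of dimension $s$ and codimension $q\ge1$ in
a complex manifold $Z$, with ideal sheaf $\cI$ and ample normal bundle.
\begin{enumerate}
\item\label{item:formal}
For every holomorphic vector bundle $E$ defined near $Y$, the map
\[
 \varinjlim_{W\supset Y}H^j(W,E)\longrightarrow
 \varprojlim_kH^j(Y,E/\cI^kE)
\]
is bijective for $j<s$ and injective for $j=s$. Here $W$ runs over the open
neighbourhoods of $Y$.
\item\label{item:algebraic}
If $Z$ is projective and $U=Z\setminus Y$, then
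$H^i(U,\cF)\to H^i(U^{\an},\cF^{\an})$ is bijective for every coherent
algebraic sheaf $\cF$ on $U$ and every $i\ge q$.
\end{enumerate}
\end{theorem}

The third problem concerns ampleness itself. The criteria of Grauert
\cite{Grauert} and Kobayashi \cite{Kobayashi} describe the ampleness of $E$
by pseudoconvexity in the dual bundle $E^*$. Kobayashi asked for a criterion
on $E$, and \cite{LW} shows that neither positive Finsler curvature nor
convexity of the complement of the zero section gives one. Cohomological
convexity does. We write $\PP(E)$ for the bundle of lines in $E$.

\begin{corollary}\label{cor:criterion}
A holomorphic vector bundle $E$ of rank $r$ on a compact complex manifold
$Y$ is ample if and only if
$U_E=\PP(\cO_Y\oplus E)\setminus\PP(\cO_Y)$ is cohomologically $r$-convex.
\end{corollary}

\begin{remark}
The range in Theorem~\ref{thm:finite} is sharp, since $H^{r-1}(U_E,\cO)$ is
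infinite-dimensional for ample $E$ by \eqref{eq:weights} below. The theorem
applies to the fourfolds of \cite{LW}, so it cannot be deduced from a
$q$-convex exhaustion of the complement. We do not decide whether vanishing
for all algebraic sheaves on $Z\setminus Y$ forces vanishing for all
analytic ones.
\end{remark}

We start from a classical construction. If $Y$ is the zero locus of a
holomorphic section $v$ of an ample bundle of rank $q$, the covectors $\xi$
with $\xi(v)=1$ form an affine variety $T$, fibred over $Z\setminus Y$ with
fibre $\C^{q-1}$. This is the standard proof of Sommese's Lefschetz theorem
\cite{Sommese}, \cite[\S7.1]{Lazarsfeld}. In general there is no such
section, but there is always a smooth one near $Y$ that is holomorphic in
suitable local frames. The resulting manifold $T$ has no natural complex
structure. It has local complex structures, which disagree on overlaps, and
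Kobayashi's metric on the conormal bundle gives one function that is
strictly plurisubharmonic for all of them.

This suffices because the topological inverse image of a sheaf does not
depend on a complex structure on $T$. We resolve it locally by the relative
de Rham complex, as in the Penrose transform \cite{Buchdahl}, and apply the
bumping method of \cite{AG} on $T$. The outcome is a vanishing theorem for
cohomology with compact supports near $Y$ (Theorem~\ref{thm:vanishing}).
Duality turns it into Theorem~\ref{thm:finite}.

For the comparison theorem we use the deformation to the normal bundle,
which also appears in \cite{KP}. On this space the vanishing theorem yields
an exponential estimate for $\db$ with values in $\cI^k/\cI^{2k}$
(Proposition~\ref{prop:block}). We can then double the order of a formal
solution at each step, as in Newton's method, and the resulting series
converges.

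Section~\ref{sec:prelim} collects the standard facts that we use.
Section~\ref{sec:vanishing} proves the vanishing theorem.
Section~\ref{sec:finite} deduces Theorem~\ref{thm:finite} and
Corollary~\ref{cor:criterion}, and Section~\ref{sec:comparison} proves
Theorem~\ref{thm:comparison}.

\section{Preliminaries}\label{sec:prelim}

This section fixes conventions on Finsler metrics, compact supports, and
bounded forms. All manifolds are second countable and of pure dimension.

\subsection{Finsler metrics and ampleness}

A \emph{squared Finsler metric} on a smooth complex vector bundle is a
smooth positive function $G$ on the complement of the zero section with
$G(\lambda\xi)=|\lambda|^2G(\xi)$. Suppose that the bundle is
$O\times\C^q$, with $O$ a complex manifold. The Levi form
$\mathcal L_{\log G}$ then descends to $O\times\PP^{q-1}$. We have
$\mathcal L_G=G(\mathcal L_{\log G}+|\partial\log G|^2)$, and
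$\partial\log G$ takes the value one on the radial vector. Hence $G$ is
strictly plurisubharmonic exactly when the descended form is positive
definite.

\begin{theorem}[Kobayashi {\cite[Theorem~5.1]{Kobayashi}}]\label{thm:kob}
A holomorphic vector bundle $N$ on a compact complex manifold is ample if
and only if $N^*$ has a strictly plurisubharmonic squared Finsler metric.
\end{theorem}

\subsection{Cohomology with compact supports}

Let $\cK$ be a bounded complex of sheaves on a manifold, and let $A$ be a
locally closed subset. We write $H^j_c(A,\cK)$ for the hypercohomology with
compact supports of the sheaf-theoretic restriction $\cK|_A$. For $A'$ open
in $A$ there is an exact sequence
\begin{equation}\label{eq:les}
 \cdots\to H^j_c(A',\cK)\to H^j_c(A,\cK)\to
 H^j_c(A\setminus A',\cK)\to H^{j+1}_c(A',\cK)\to\cdots.
\end{equation}
These groups commute with increasing open unions, and direct images with
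proper supports are computed fibre by fibre; see
\cite[Chapters~II--III]{KS}.

For a coherent sheaf $\cF$ on a complex manifold of dimension $n$, put
$\mathbb D\cF=R\mathcal Hom(\cF,\Omega^n)$. Let $S$ be a Stein open set on
which $\cF$ has a finite free resolution. Then, naturally in $S$,
\begin{equation}\label{eq:serre}
 H^j_c(S,\mathbb D\cF)=0\quad(j\ne n),\qquad
 H^n_c(S,\mathbb D\cF)=\cF(S)',
\end{equation}
where the prime denotes the topological dual. For free $\cF$ this is Serre
duality \cite{Serre55}. The general case follows by dualizing the exact
sequence of Fr\'echet spaces given by the resolution.

If $\varphi$ is a continuous plurisubharmonic function on a Stein manifold
$S$, then $\{\varphi<0\}$ is Stein and Runge in $S$; see
\cite[\S\S4.3, 5.2]{Hormander}. This gives the local input for our argument.

\begin{lemma}\label{lem:runge}
Let $S$ be a Stein manifold of dimension $n$, and let $\varphi$ be a
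continuous plurisubharmonic function on $S$. Let $\cK$ be a bounded complex
in nonnegative degrees whose terms are finite free $\cO_S$-modules and whose
differentials are $\C$-linear. Then $H^j_c(\{\varphi\ge0\},\cK)=0$ for
$j<n$.
\end{lemma}

\begin{proof}
Filtering $\cK$ by degree reduces the claim to $\cK=\cO_S$. By Serre
duality, the groups $H^j_c(S,\cO)$ and $H^j_c(\{\varphi<0\},\cO)$ vanish for
$j<n$. The map between them in degree $n$ is injective, because it is the
transpose of a restriction map with dense image. Now apply \eqref{eq:les}.
\end{proof}

We call a complex of $\cO$-modules \emph{admissible} if it is locally
quasi-isomorphic to a bounded complex of finite free $\cO$-modules in
nonnegative degrees. Vector bundles are admissible, and so is $\mathbb D\cF$
for every coherent $\cF$.

\subsection{Bounded forms and mapping cones}\label{subsec:cones}

Let $E$ be a Hermitian holomorphic vector bundle on a Hermitian manifold.
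For an open set $O$, let $\cB^j(O,E)$ be the Banach space of measurable
$E$-valued $(0,j)$-forms with finite norm
\[
 \|a\|=\|a\|_{L^\infty(O)}+\|\db a\|_{L^\infty(O)}.
\]
We call a form \emph{locally bounded} if it lies locally in these spaces. By
the uniform estimates for $\db$ on balls \cite[Chapter~2]{HL}, the locally
bounded forms give a fine resolution of $E$.

Let $f:E_1\to E_0$ be multiplication by a holomorphic section of a line
bundle whose zero set is a divisor. The \emph{cone of $f$} consists in
degree $j$ of the pairs $(a,b)$ of locally bounded forms, where $a$ has
degree $j$ and values in $E_0$, and $b$ has degree $j+1$ and values in
$E_1$. We put
\[
 d(a,b)=(\db a+fb,\,-\db b),\qquad \|(a,b)\|=\|a\|+\|b\|.
\]
The cone computes the cohomology of $\operatorname{coker}f$. If $\chi$ is a
smooth function equal to one near the zeros of $f$, define
\begin{equation}\label{eq:cutoff}
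 h(a,b)=\bigl(0,(1-\chi)f^{-1}a\bigr),\qquad
 Q(a,b)=\bigl(\chi a,\ \chi b-f^{-1}\db\chi\wedge a\bigr).
\end{equation}
A direct calculation gives $Q=\Id-dh-hd$. In particular, $Q$ commutes
with $d$.

\section{A vanishing theorem near the submanifold}\label{sec:vanishing}

This section proves the statement that takes the place of a $q$-convex
exhaustion. We first write $Y$ as the zero set of a smooth section with good
local properties. We then carry out the bumping method on the associated
affine bundle.

\subsection{Positive equations}

Let $\Sigma$ be a closed subset of a complex manifold $M$. A \emph{positive
equation of rank $q$} for $\Sigma$ consists of a smooth Hermitian vector
bundle $\cN$ of rank $q$ on $M$, a smooth section $v$ of $\cN$ with zero set
$\Sigma$, and a squared Finsler metric $G$ on $\cN^*$, subject to the
following condition. Every point of $M$ has a neighbourhood $O$ with a
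smooth frame of $\cN$ in which
\begin{enumerate}
\item $v$ is a holomorphic map $O\to\C^q$, and
\item $G$, written in the dual frame, is strictly plurisubharmonic on
$O\times(\C^q\setminus\{0\})$.
\end{enumerate}
We call these frames \emph{distinguished}. The transition matrices between
them are not required to be holomorphic.

\begin{lemma}\label{lem:equation}
Let $Y\subset Z$ be a compact submanifold of codimension $q$ with ample
normal bundle $N$. Then $Y$ has a positive equation of rank $q$ on a
neighbourhood $M$. One can arrange that $M$ is covered by holomorphic charts
$(y,w)$ with distinguished frames in which $v=w$, and that the sets
$\{|v|\le\rho\}$ are compact for small $\rho$ and form a basis of
neighbourhoods of $Y$.
\end{lemma}

\begin{proof}
Let $\cN$ be the pull-back of $N$ under a smooth retraction onto $Y$, with
any Hermitian metric. Cover $Y$ by finitely many charts $O_\alpha$ with
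coordinates $(y^\alpha,w^\alpha)$ in which $Y=\{w^\alpha=0\}$. We may choose
smooth frames $\varepsilon^\alpha:\C^q\to\cN|_{O_\alpha}$ that restrict on
$Y$ to the frame $\partial/\partial w^\alpha$ of $N$. Take
$\chi_\alpha\in C^\infty_c(O_\alpha)$ with sum one near $Y$, and set
\[
 v=\sum_\beta\chi_\beta\,\varepsilon^\beta(w^\beta).
\]

Fix a point of $Y\cap O_\alpha$. Near this point, each $w^\beta$ that occurs
in the sum can be written as $A_\beta w^\alpha$ with a holomorphic matrix
$A_\beta$. Along $Y$ this matrix is $\partial w^\beta/\partial w^\alpha$, so
$\varepsilon^\beta A_\beta=\varepsilon^\alpha$ there. Consequently
$e=\sum_\beta\chi_\beta\varepsilon^\beta A_\beta$ is a frame near the point,
it is holomorphic along $Y$, and $v=e(w^\alpha)$.

Let $G_0$ be the pull-back to $\cN^*$ of a metric given by
Theorem~\ref{thm:kob}, and put $G=\exp(C|v|^2)G_0$. Write $G$ in the frame
dual to $e$ on an open set $O$, and consider Levi forms at points of
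$(O\cap Y)\times\PP^{q-1}$. The form $\mathcal L_{\log G_0}$ is positive
definite on the tangent space of this submanifold. The form
$\mathcal L_{|v|^2}$ is semipositive, and its kernel is the same tangent
space. Thus, over any compact subset of $O\cap Y$, the form
$\mathcal L_{\log G}$ is positive definite for all large $C$. Finitely many
such compact sets cover $Y$, so one value of $C$ works for all of them.
Positivity then persists on a neighbourhood of $Y$, on which we may assume
that $v$ vanishes only along $Y$. A relatively compact open neighbourhood
$M$ of $Y$ inside it has all the stated properties.
\end{proof}

\subsection{Bumping on the affine bundle}

The function $\psi$ in the next statement allows $\Sigma$ to be noncompact.
We need this freedom only in Section~\ref{sec:comparison}.

\begin{theorem}\label{thm:vanishing}
Let $M$ be a complex manifold of dimension $n$, and let $(\cN,v,G)$ be a
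positive equation of rank $q$ for $\Sigma\subset M$. Let $\psi$ be a
continuous plurisubharmonic function on $M$, and put
\[
 A(\rho)=\{\psi<0,\ 0<|v|\le\rho\}.
\]
Suppose that $K=\{\psi\le0,\ |v|\le\rho_0\}$ is compact, where $\rho_0>0$.
Then there is $\rho_1\in(0,\rho_0)$ such that the restriction map
\[
 H^j_c(A(\rho_0),\cK)\longrightarrow H^j_c(A(\rho_1),\cK)
\]
is zero for every admissible complex $\cK$ on $M\setminus\Sigma$ and every
$j\le n-q$.
\end{theorem}

\begin{proof}
\textbf{The affine bundle.}
Put
\[
 T=\{(z,\xi)\in\cN^*:\xi(v(z))=1\},\qquad \Phi=G|_T.
\]
The projection $p:T\to M\setminus\Sigma$ is a smooth bundle of complex
affine spaces of dimension $q-1$. A distinguished frame over $O$ identifies
$p^{-1}(O\setminus\Sigma)$ with a smooth complex hypersurface of
$O\times\C^q$. For this local complex structure, $T$ has dimension $n+q-1$,
the map $p$ is a holomorphic submersion, and $\Phi$ is strictly
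plurisubharmonic.

There is a constant $C\ge1$ such that, over $K$,
\begin{equation}\label{eq:critical}
 \begin{aligned}
 \Phi&\ge C^{-1}|v|^{-2}&&\text{everywhere},\\
 \Phi&\le C|v|^{-2}&&\text{at critical points of $\Phi$ on the fibres of $p$}.
 \end{aligned}
\end{equation}
The first inequality follows from $1\le|\xi||v|$. At a critical point on a
fibre, the vector $\partial_\xi G\in\cN_z$ is a multiple of $v$, and Euler's
identity shows that it equals $Gv$. Homogeneity and compactness give
$|\partial_\xi G|^2\le CG$, which proves the second inequality.

Fix $c>C\rho_0^{-2}$, and put $T_c=p^{-1}(A(\rho_0))\cap\{\Phi\ge c\}$. We
claim that
\begin{equation}\label{eq:claim}
 H^i_c(T_c,p^{-1}\cK)=0\qquad(i<n+q-1).
\end{equation}
Here $p^{-1}$ is the inverse image of sheaves of vector spaces. It is enough
to prove this for $T_c\cap\{\Phi<c'\}$, for each $c'>c$.

\textbf{Decomposition into small pieces.}
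The set $L=p^{-1}(K\setminus\Sigma)\cap\{c\le\Phi\le c'\}$ is compact. Cover
it by open sets $B_1,\ldots,B_l$ of $T$, each of one of two types.
\begin{itemize}
\item[(I)] $B_a$ is a coordinate ball for one of the local complex
structures. It lies over an open subset of $\{|v|<\rho_0\}$ on which $\cK$
is represented by a bounded free complex in nonnegative degrees.
\item[(II)] $B_a=B'\times J$, where $J$ is an open interval, $\Phi$ is the
coordinate on $J$, and $p$ factors through $B'$.
\end{itemize}
Points with $|v|<\rho_0$ have neighbourhoods of type (I). At points of $L$
with $|v|=\rho_0$, the map $(p,\Phi)$ is a submersion by
\eqref{eq:critical}, so they have neighbourhoods of type (II). We take each
$B_a$ relatively compact in a larger set of the same type.

Choose nonnegative $\theta_a\in C_c^\infty(B_a)$ with $\sum\theta_a\le1$,
and with equality on $L$. Let $\delta$ be $c'-c$ divided by a large integer,
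and put
\[
 \Phi_a=\Phi-\delta(\theta_1+\dots+\theta_a)\qquad(0\le a\le l).
\]
If $\delta$ is small, all these functions are plurisubharmonic on every set
of type (I), and strictly increasing along $J$ on every set of type (II).

For $b\in\{c,c+\delta,\ldots,c'-\delta\}$, the open sets $\{\Phi_a<b\}$ give
a finite increasing filtration of $T_c\cap\{b\le\Phi<b+\delta\}$. It begins
with the empty set, ends with the whole set, and has successive differences
\[
 \Delta=p^{-1}(A(\rho_0))\cap\{\Phi_a<b\le\Phi_{a-1}\}
 \subset\operatorname{supp}\theta_a.
\]
By \eqref{eq:les}, it remains to show that $H^i_c(\Delta,p^{-1}\cK)=0$ for
$i<n+q-1$.

\textbf{The two local calculations.}
Suppose that $B_a$ has type (I). Then $\Delta$ is the subset
$\{\Phi_{a-1}\ge b\}$ of the Stein manifold
\[
 S=B_a\cap\{\psi\circ p<0,\ \Phi_a<b\}.
\]
The relative holomorphic de Rham complex $\Omega^\bullet_{T/M}$ resolves
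$p^{-1}\cO_M$. Hence $p^{-1}\cK$ is quasi-isomorphic on $B_a$ to the total
complex of $\Omega^\bullet_{T/M}\otimes_{p^{-1}\cO_M}p^{-1}\cK$. Its terms
are finite free $\cO_{B_a}$-modules in nonnegative degrees, so
Lemma~\ref{lem:runge} gives the required vanishing.

Suppose that $B_a$ has type (II). A nonempty fibre of $\Delta\to B'$ is an
interval that is relatively compact in $J$, closed on the left, and open on
the right. The complex $p^{-1}\cK$ is constant along it. A half-open
interval has no cohomology with compact supports and constant coefficients.
Thus $H^i_c(\Delta,p^{-1}\cK)=0$ for every $i$. This proves
\eqref{eq:claim}.

\textbf{Return to the base.}
Choose $\rho_1<\rho_0$ with $C^{-1}\rho_1^{-2}\ge c$. By
\eqref{eq:critical}, we have closed inclusions
\[
 p^{-1}(A(\rho_1))\subset T_c\subset p^{-1}(A(\rho_0)).
\]
The fibres of $p$ are oriented cells of real dimension $2q-2$. Integration
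along them gives isomorphisms
\[
 H^{j+2q-2}_c(p^{-1}(A(\rho)),p^{-1}\cK)\simeq H^j_c(A(\rho),\cK)
\]
that commute with restriction. The map in the theorem therefore factors
through $H^{j+2q-2}_c(T_c,p^{-1}\cK)$. For $j\le n-q$, this group is zero by
\eqref{eq:claim}.
\end{proof}

\section{Finiteness on the complement}\label{sec:finite}

We now pass from compact supports to ordinary cohomology. Serre duality is
not available in advance, since the cohomology groups might fail to be
Hausdorff. The main point of this section is to show that the coboundary
maps have closed range.

\subsection{A criterion for finiteness}

\begin{proposition}\label{prop:criterion}
Let $\cF$ be a coherent sheaf on a complex manifold $U$ of dimension $n$,
and let $q\ge1$. Suppose that every open set $U_1\Subset U$ is contained in
an open set $U_2\Subset U$ such that
\[
 H^j_c(U\setminus U_1,\mathbb D\cF)\longrightarrow
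 H^j_c(U\setminus U_2,\mathbb D\cF)
\]
is zero for all $j\le n-q$. Then $\dim H^k(U,\cF)<\infty$ for all $k\ge q$.
\end{proposition}

\begin{proof}
\textbf{The dual \v Cech complex.}
Choose a countable locally finite cover of $U$ by coordinate balls
$\{|z_i|<1\}$, each relatively compact in a chart on which $\cF$ has a
finite free resolution. We arrange that the balls $V_i(r)=\{|z_i|<r\}$ cover
$U$ for all $r\in[\frac12,1]$. Let $C^\bullet(r)$ be the alternating
\v Cech complex of $\cF$ for the cover $(V_i(r))$. Its topological dual
$(C_\bullet(r),\partial)$ has terms
\[
 C_k(r)=\bigoplus_{i_0<\dots<i_k}
 \cF\bigl(V_{i_0}(r)\cap\dots\cap V_{i_k}(r)\bigr)'.
\]
For a finite set $J$ of indices, let $C_\bullet(r,J)$ be the subcomplex with
all indices in $J$, and put $U_{r,J}=\bigcup_{i\in J}V_i(r)$. We omit $r$
when it equals one.

The constant sheaf on a union of open sets has a left resolution by the
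constant sheaves of their finite intersections, extended by zero. Tensor
this resolution with $\mathbb D\cF$ and apply \eqref{eq:serre}. We obtain
natural isomorphisms
\begin{equation}\label{eq:cech}
 \begin{aligned}
 H_k(C_\bullet(r))&=H^{n-k}_c(U,\mathbb D\cF),\\
 H_k\bigl(C_\bullet(r)/C_\bullet(r,J)\bigr)
  &=H^{n-k}_c(U\setminus U_{r,J},\mathbb D\cF).
 \end{aligned}
\end{equation}
Each intersection of balls of radius $r$ is Runge in the corresponding
intersection of unit balls. Thus $C_\bullet(r)$ is a subcomplex of
$C_\bullet$, and the quotient is acyclic by \eqref{eq:cech}.

The space $C^k$ is a Fr\'echet--Schwartz space. Its dual is therefore an
increasing union $C_k=\bigcup_lB_k^l$ of Banach spaces with compact
inclusions, whose unit balls are the polars of a basis of neighbourhoods of
zero. A continuous seminorm on $C^k$ is controlled by finitely many compact
sets, so each $B^l_k$ lies in some $C_k(r,J)$ with $r<1$. Conversely, each
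such $C_k(r,J)$ lies in some $B^l_k$, because restriction to finitely many
relatively compact open sets is a compact operator.

\textbf{Control of primitives.}
Fix $k\ge q$ and $l$. We claim that there is $m$ such that
\begin{equation}\label{eq:control}
 x\in C_k,\quad\partial x\in B^l_{k-1}
 \quad\Longrightarrow\quad x\in B^m_k+\partial C_{k+1}.
\end{equation}
Choose $r<1$ and $J$ with $B^l_{k-1}\subset C_{k-1}(r,J)$. Apply the
hypothesis to $U_1=U_{r,J}$, and choose a finite set $J'\supset J$ with
$U_2\subset U_{r,J'}$. Since $C_\bullet/C_\bullet(r)$ is acyclic, we may
change $x$ by a boundary and assume that $x\in C_k(r)$. It is then a cycle
modulo $C_\bullet(r,J)$. By \eqref{eq:cech} and the hypothesis, it is a
boundary modulo $C_\bullet(r,J')$. Any $m$ with $C_k(r,J')\subset B^m_k$
satisfies \eqref{eq:control}.

\textbf{Closed range.}
Put $R=\partial C_k\cap B^l_{k-1}$. For $a=m$ and $a=m+1$, consider the
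Banach space
\[
 X_a=\{x\in B^a_k:\partial x\in B^l_{k-1}\}
\]
with the graph norm. By \eqref{eq:control}, $\partial$ maps both spaces onto
$R$. The two quotient norms on $R$ are equivalent by the open mapping
theorem.

They are also equivalent to the norm of $B^l_{k-1}$. Otherwise there is a
bounded sequence $(x_\nu)$ in $X_m$ such that $\partial x_\nu$ has quotient
norm one and tends to zero in $B^l_{k-1}$. A subsequence converges in
$B^{m+1}_k$ to a cycle $x$. Along it, $x_\nu-x$ tends to zero in $X_{m+1}$,
which contradicts the equivalence of the quotient norms. Hence
$\partial C_k\cap B^l_{k-1}$ is closed in $B^l_{k-1}$ for every $l$.

The unit ball of $B^l_{k-1}$ is compact in $B^{l+1}_{k-1}$. Its intersection
with $\partial C_k$ is therefore compact there, and so is weak-$*$ compact.
By the Krein--\v Smulian theorem, $\partial C_k$ is weak-$*$ closed. By the
closed range theorem, $C^{k-1}\to C^k$ has closed image. For these theorems
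in Fr\'echet spaces, see \cite[IV.6.4 and IV.7.7]{Schaefer}.

\textbf{Finite dimension.}
The last step applies in degrees $k$ and $k+1$. Hence $H^k(U,\cF)$ is a
Fr\'echet space with dual $H_k(C_\bullet)$. By \eqref{eq:control},
\[
 H_k(C_\bullet)=
 (\ker\partial\cap B^a_k)\big/(\partial C_{k+1}\cap B^a_k)
 \qquad(a=m,\,m+1).
\]
Both quotients are Banach spaces, and the natural bijection from the first
to the second is compact. They are therefore finite-dimensional, and so is
$H^k(U,\cF)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Put $U=Z\setminus Y$, and take the positive equation of
Lemma~\ref{lem:equation}. We use Theorem~\ref{thm:vanishing} with $\psi=-1$
and $\cK=\mathbb D\cF$. Given $U_1\Subset U$, choose $\rho_0$ so small that
$\{|v|\le\rho_0\}$ is compact and disjoint from $U_1$. Let $\rho_1$ be given
by the theorem, and put $U_2=U\setminus A(\rho_1)$. This set is open and
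relatively compact in $U$. Restriction from $U\setminus U_1$ to
$U\setminus U_2=A(\rho_1)$ factors through $A(\rho_0)$, so it is zero in
degrees at most $\dim Z-q$. Proposition~\ref{prop:criterion} completes the
proof.
\end{proof}

\subsection{A characterization of ampleness}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
The submanifold $\PP(\cO_Y)$ has normal bundle $E$, so ampleness implies
cohomological $r$-convexity by Theorem~\ref{thm:finite}.

For the converse, note that $U_E$ is the total space of $\cO_{\PP(E)}(1)$.
Let $\cF$ be a coherent sheaf on $Y$, and use the same letter for its
pull-backs. Taylor expansion along the fibres shows that $H^i(U_E,\cF)$
contains the direct sum over $k\ge0$ of the groups
\begin{equation}\label{eq:weights}
 H^i\bigl(\PP(E),\cF(-k-r)\bigr)\simeq
 H^{i-r+1}(Y,\cF\otimes\det E\otimes\Sym^kE).
\end{equation}
If $U_E$ is cohomologically $r$-convex, these groups vanish for $i=r$ and
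large $k$. Taking $\cF=\mathfrak m_y^2\otimes\det E^*$, we see that
$\Sym^kE$ generates its $1$-jets at $y$ for some $k\ge1$. The sections of
$\cO_{\PP(E^*)}(k)$ and of its positive powers then define an immersion near
the fibre over $y$. By compactness, one power defines an immersion of all of
$\PP(E^*)$. Thus $\cO_{\PP(E^*)}(1)$ is positive, and $E$ is ample.
\end{proof}

\section{Hartshorne's comparison conjecture}\label{sec:comparison}

Let $Y\subset Z$ and $E$ be as in Theorem~\ref{thm:comparison}, let $N$ be
the normal bundle, and put $n=s+q$. Fix a positive equation $(\cN,v,G)$ as
in Lemma~\ref{lem:equation}, on a neighbourhood $M$ where $E$ is defined.
Pull-backs of $E$ are again denoted by $E$, and all manifolds and bundles
carry fixed Hermitian metrics.

We first obtain a $\db$-estimate on the deformation to the normal bundle. It
gives an exponential bound for $\cI^kE/\cI^{2k}E$, from which we deduce the
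formal comparison. The algebraic comparison then follows by duality.

\subsection{An estimate on the deformation to the normal bundle}

Let $\mathcal M$ be the blow-up of $M\times\C$ along $Y\times\{0\}$, with
the strict transform of $M\times\{0\}$ removed. Over a chart $(y,w)$ of $M$,
it has coordinates $(y,\zeta,t)$ with $w=t\zeta$, where $t$ is the
coordinate on $\C$. The section $v'=v/t$ of the pull-back of $\cN$ is smooth
on $\mathcal M$, and it equals $\zeta$ in a distinguished frame. Its zero
set is $\Sigma\simeq Y\times\C$.

Put $G'=\exp(|v'|^2+|t|^2)G$. Over $\Sigma$, the Levi form of $\log G'$ is a
sum of three semipositive forms. A vector in their common kernel has no
component along $y$ or $\PP^{q-1}$ because of $\log G$, none along $\zeta$
because of $|v'|^2$, and none along $t$ because of $|t|^2$. Hence
$(\cN,v',G')$ is a positive equation for $\Sigma$ on a neighbourhood of
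$\Sigma$. For small $\rho$, the set $\{|t|\le1,\ |v'|\le\rho\}$ is a compact
subset of this neighbourhood.

Let $X\to M$ be the blow-up along $Y$, let $D$ be its exceptional divisor,
and let $\sigma$ be the canonical section of $\cO_X(D)$. Give $\cO_X(D)$ the
smooth metric for which $|\sigma|=|v|$. The map
$(y,\zeta,t)\mapsto(y,t\zeta,[\zeta])$ defines
\[
 \pi:V=\mathcal M\setminus\Sigma\longrightarrow X,
\]
and identifies $V$ with the complement of the zero section in $\cO_X(D)$. If
$u$ is the tautological section of $\pi^*\cO_X(D)$, then
\[
 \sigma=tu,\qquad |u|=|v'|.
\]
We write $V(\rho)=\{|u|<\rho\}\subset V$.

\begin{lemma}\label{lem:estimate}
For every small $\rho_0>0$ there is $\rho_1\in(0,\rho_0)$ with the following
property. For each compact set $K\subset V\cap\{|t|<1\}$ there is a constant
$C$ such that, for all $k\ge1$ and $j\le s$, every bounded cocycle $\theta$
of degree $j$ in the cone of $t^k:E\to E$ on $V(\rho_0)$ that vanishes
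outside $K$ satisfies
\[
 \theta=d\eta\ \text{ on }V(\rho_1),\qquad \|\eta\|\le C\|\theta\|
\]
for some $\eta$.
\end{lemma}

\begin{proof}
We first treat single forms. Apply Theorem~\ref{thm:vanishing} in dimension
$n+1$, with $\psi=|t|-1$ and initial radius $\rho_0/2$, and call the
resulting radius $\rho'$. Let $\alpha\in\cB^j(V(\rho_0),E)$ be $\db$-closed
and vanish outside $K$, with $j\le s+1$. It defines a class in
$H^j_c(A(\rho_0/2),E)$, and this class restricts to zero on $A(\rho')$.
Hence $\alpha=\db\beta$ on $V(\rho')$, where $\beta\in\cB^{j-1}(V(\rho'),E)$
vanishes outside a compact subset of $V\cap\{|t|<1\}$.

Let $(K_\nu)$ be an exhaustion of $V\cap\{|t|<1\}$ by compact sets. For each
$\nu$, the pairs $(\alpha,\beta)$ as above with $\beta$ vanishing outside
$K_\nu$ form a Banach space. The images of these spaces cover the Banach
space of all the forms $\alpha$. By Baire's theorem and the open mapping
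theorem, one of them maps onto it. Thus we may take $\beta$ to vanish
outside a fixed compact set $K'\subset V\cap\{|t|<1\}$, with
$\|\beta\|\le C\|\alpha\|$.

Now let $\theta=(\alpha,\beta)$ be a cocycle as in the statement. Since
$\beta$ is closed and has degree at most $s+1$, we can solve
$\db\beta'=-\beta$ on $V(\rho')$. The form $\alpha-t^k\beta'$ is closed and
vanishes outside $K\cup K'$. As $|t|<1$ there, its norm is at most
$C\|\theta\|$, with $C$ independent of $k$. Apply the first part again, with
$\rho'$ in place of $\rho_0$. This gives a radius $\rho_1$ and a solution of
$\db\alpha'=\alpha-t^k\beta'$ on $V(\rho_1)$. Take $\eta=(\alpha',\beta')$.
The radii $\rho'$ and $\rho_1$ do not depend on $K$.
\end{proof}

\subsection{An exponential bound for primitives}

Fix a small $\rho_0<1$, and put $W=\{|\sigma|<\rho_0\}\Subset X$. Let
$\mathcal C_k$ be the complex of bounded elements in the cone of
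\[
 \sigma^k:E(-2kD)\longrightarrow E(-kD)
\]
on $W$. The bundles carry the tensor product metrics.

\begin{proposition}\label{prop:block}
There are $k_0$ and $\Lambda\ge1$ such that, for $k\ge k_0$ and $j\le s$,
every exact $\gamma\in\mathcal C_k^j$ has a primitive
$c\in\mathcal C_k^{j-1}$ with $\|c\|\le\Lambda^k\|\gamma\|$.
\end{proposition}

\begin{proof}
We show how to replace an arbitrary primitive by a smaller one. Let $\rho_1$
be given by Lemma~\ref{lem:estimate}. The letter $C$ denotes constants that
are independent of $k$, of $\gamma$, and of the primitive.

\textbf{Passing between $X$ and $V$.}
Since $\sigma=tu$, the formula
\[
 L(a,b)=(u^k\pi^*a,\ u^{2k}\pi^*b)
\]
defines a chain map from $\mathcal C_k$ to the cone of $t^k$ on
$\pi^{-1}(W)\cap V(\rho_0)$.

Choose a smooth function $\lambda$ of $|u|$ that is zero for
$|u|\le\rho_1/4$ and one for $|u|\ge\rho_1/2$. For a $(0,j)$-form $\alpha$,
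integration along the fibres of $\pi$ defines
\[
 J\alpha=\frac1{2\pi i}\int_{V/X}\db\lambda\wedge\frac{du}{u}\wedge\alpha.
\]
Here $du/u$ is computed in a local holomorphic frame of $\cO_X(D)$. A change
of frame adds a $(1,0)$-form from $X$, which does not contribute to the
integral. The operator $J$ commutes with $\db$ and with multiplication by
$\sigma$, is bounded over $W$, and satisfies $J\pi^*a=a$. Hence
\[
 P(\alpha,\beta)=\bigl(J(u^{-k}\alpha),\ J(u^{-2k}\beta)\bigr)
\]
is a chain map with $PL=\Id$. It involves only the values on
$\{\rho_1/4\le|u|\le\rho_1/2\}$, and its norm is at most $C(4/\rho_1)^{2k}$.

Finally, choose a smooth function $\chi(t)$ that is one for $|t|\le1/3$ and
zero for $|t|\ge1/2$. Let $h$ and $Q$ be the operators \eqref{eq:cutoff} for
$f=t^k$. On any fixed relatively compact subset of $V$, their norms are at
most $C3^k$. An element in the image of $QL$ vanishes unless
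$|\sigma|\le|u|/2$, so it extends by zero to $V(\rho_0)$.

\textbf{Improving a primitive.}
Let $dc=\gamma$. Put $\rho=\rho_1^2/100$, and choose a smooth function
$\kappa$ of $|u|$ that is zero for $|u|\le\rho/2$ and one for $|u|\ge\rho$.
Consider the cocycle
\[
 \theta=d(\kappa\,QLc)=\kappa\,QL\gamma+[d,\kappa]\,QLc .
\]
It vanishes outside the compact set
$\{\rho/2\le|u|\le\rho_0,\ |t|\le1/2\}$. The commutator is, up to sign,
exterior multiplication by $\db\kappa$ on each component. It is supported
where $|u|\le\rho$, and there the operator $L$ contributes a factor
$\rho^k$. Therefore
\[
 \|\theta\|\le C3^k\bigl(\|\gamma\|+\rho^k\|c\|\bigr).
\]
Lemma~\ref{lem:estimate} gives $\eta$ on $V(\rho_1)$ with $d\eta=\theta$ and
$\|\eta\|\le C\|\theta\|$. Set
\[
 c'=P\eta+PhL\gamma .
\]
We have $\theta=QL\gamma$ on the region used by $P$. Since $\gamma$ is
closed, we also have $dhL\gamma=L\gamma-QL\gamma$. It follows that
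$dc'=PL\gamma=\gamma$. Moreover,
\begin{equation}\label{eq:contract}
 \|c'\|\le C\Bigl(\frac{48}{\rho_1^2}\Bigr)^k
 \bigl(\|\gamma\|+\rho^k\|c\|\bigr)
 \le C\Bigl(\frac{48}{\rho_1^2}\Bigr)^k\|\gamma\|+C2^{-k}\|c\|.
\end{equation}

Choose $k_0$ with $C2^{-k_0}\le\frac12$, and let $\mu$ be the infimum of the
norms of the primitives of $\gamma$. For $k\ge k_0$, inequality
\eqref{eq:contract} gives $\mu\le2C(48/\rho_1^2)^k\|\gamma\|$. This proves
the proposition for a suitable $\Lambda$.
\end{proof}

\subsection{From formal solutions to convergent solutions}

For a coherent sheaf $\mathcal G$ defined near $Y$, write
\[
 H^j_{\mathrm{conv}}(\mathcal G)=H^j(Y,\mathcal G|_Y),\qquad
 \widehat H^j(\mathcal G)=\varprojlim_kH^j(Y,\mathcal G/\cI^k\mathcal G).
\]
The restriction is sheaf-theoretic, so the first group is the direct limit
of the cohomology of the neighbourhoods of $Y$. By ampleness of $N$
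\cite[Proposition~3.3]{Hartshorne66} and Serre duality on $Y$, there is
$m\ge1$ such that $H^j(Y,E\otimes\Sym^kN^*)=0$ for $j<s$ and $k\ge m$.
Consequently,
\begin{equation}\label{eq:graded}
 H^j(Y,\cI^mE/\cI^kE)=0\qquad(j<s,\ k\ge m).
\end{equation}

\begin{proposition}\label{prop:converge}
The map $H^j_{\mathrm{conv}}(\cI^mE)\to\widehat H^j(\cI^mE)$ is injective
for $j\le s$.
\end{proposition}

\begin{proof}
For $k\ge0$, the direct image of $\cO_X(-kD)$ on $M$ is $\cI^k$, and its
higher direct images vanish. We may therefore compute on $X$. Let $\xi$ be a
class in the kernel. Choose $\rho_0$ so small that $\xi$ is represented by a
closed form $x_m\in\cB^j(W,E(-mD))$.

For $k=m,2m,4m,\ldots$, we construct $a_k\in\cB^{j-1}(W,E(-kD))$ and a
closed form $x_{2k}\in\cB^j(W,E(-2kD))$ such that
\begin{equation}\label{eq:step}
 x_k=\db a_k+\sigma^kx_{2k}.
\end{equation}
Suppose that $x_k$ has been constructed. The map
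\[
 H^j(Y,\cI^kE/\cI^{2k}E)\longrightarrow H^j(Y,\cI^mE/\cI^{2k}E)
\]
is injective by \eqref{eq:graded}. It sends the class of $x_k$ to the image
of $\xi$, which is zero. Hence $\gamma=(x_k,0)$ has a locally bounded
primitive $c$ in the cone of $\sigma^k$ on $W$. Apply \eqref{eq:cutoff} with
a cutoff that has compact support in $W$ and equals one near $D$. Then
$Qc+h\gamma$ is a bounded primitive, so $\gamma$ is exact in
$\mathcal C_k$. Any primitive $(a_k,x_{2k})$ in $\mathcal C_k$ satisfies
\eqref{eq:step}, with $x_{2k}$ closed.

For $k\ge k_0$, Proposition~\ref{prop:block} allows us to require
\[
 \|a_k\|+\|x_{2k}\|\le\Lambda^k\|x_k\|.
\]
Since $m+2m+\dots+k/2<k$, it follows that $\|x_k\|\le C\Lambda^k$ and
$\|a_k\|\le C\Lambda^{2k}$, with $C$ independent of $k$. Iterating
\eqref{eq:step} gives
\[
 x_m=\db\Bigl(\sum_{l=m,2m,\ldots,k/2}\sigma^{l-m}a_l\Bigr)
     +\sigma^{k-m}x_k .
\]
On $W\cap\{|\sigma|<\frac12\Lambda^{-2}\}$, the series converges uniformly
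and the last term tends uniformly to zero. Thus $x_m$ is exact near $D$, and
$\xi=0$.
\end{proof}

\subsection{The two comparison theorems}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
\textbf{Formal cohomology.}
The sequence $0\to\cI^mE\to E\to E/\cI^mE\to0$ gives long exact sequences
for both $H_{\mathrm{conv}}$ and $\widehat H$. The second is exact because
inverse limits of finite-dimensional vector spaces preserve exactness. For
$E/\cI^mE$ the comparison map is the identity. For $\cI^mE$ it is injective
in degrees at most $s$ by Proposition~\ref{prop:converge}, and its target is
zero in degrees less than $s$ by \eqref{eq:graded}. The five lemma proves
assertion~(\ref{item:formal}).

\textbf{Vector bundles on a projective manifold.}
Let $Z$ be projective, let $\cF$ be a vector bundle on $Z$, and put
$E=\cF^*\otimes\Omega^n_Z$. Fix $i\ge q$ and put $j=n-i\le s$. By
\cite[Theorem~2.8]{Hartshorne67},
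\[
 H^i(U,\cF)=\varinjlim_k\Ext^i_Z(\cI^kE,\Omega^n_Z).
\]
By \cite{Serre56}, the groups on the right may be computed analytically, and
the comparison map is induced by their restriction to $U^{\an}$.
Theorem~\ref{thm:finite} shows that $H^i(U^{\an},\cF^{\an})$ and
$H^{i+1}(U^{\an},\cF^{\an})$ are finite-dimensional. Thus Serre duality
\cite{Serre55} applies on $U^{\an}$ in degree $i$. The trace maps of
$U^{\an}$ and $Z$ are compatible, so the transpose of the comparison map is
the natural map
\begin{equation}\label{eq:transpose}
 H^j_c(U^{\an},E)\longrightarrow\varprojlim_kH^j(Z,\cI^kE).
\end{equation}
It is the middle arrow of a morphism between the exact sequences
\begin{gather*}
 H^{j-1}(Z,E)\to H^{j-1}_{\mathrm{conv}}(E)\to H^j_c(U^{\an},E)
 \to H^j(Z,E)\to H^j_{\mathrm{conv}}(E),\\
 H^{j-1}(Z,E)\to\widehat H^{j-1}(E)\to\varprojlim_kH^j(Z,\cI^kE)
 \to H^j(Z,E)\to\widehat H^j(E).
\end{gather*}
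By assertion~(\ref{item:formal}), this morphism is bijective on the second
terms and injective on the fifth. Hence \eqref{eq:transpose} is bijective,
and so is the comparison map.

\textbf{Coherent sheaves.}
Every coherent algebraic sheaf $\cF$ on $U$ extends to $Z$. It therefore
fits into an exact sequence $0\to\cF'\to\mathcal P\to\cF\to0$, where
$\mathcal P$ is the restriction of a vector bundle on $Z$. We use descending
induction on $i\ge q$; both sides vanish for $i>n$. Suppose that the
comparison map is bijective in degree $i+1$ for all coherent sheaves. The
five lemma first shows that it is surjective in degree $i$ for every $\cF$.
Applying this to $\cF'$ and using the five lemma again shows that it is
injective. This proves assertion~(\ref{item:algebraic}).
\end{proof}

\end{document}
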